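# The $k$-linear restriction conjecture and the bilinear endpoint

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $k$-linear restriction estimate for transversal curved hypersurfaces in $\mathbb R^n$, for all $k$ and $n$. It holds at the conjectured exponent $\frac{2(n+k)}{k(n+k-2)}$ with an $R^\varepsilon$ loss, and above that exponent with no loss. The proof allows variable coefficients and settles the $k$-linear Hörmander conjecture of Guth, Hickman and Iliopoulou. For $k=2$ we remove the loss, which gives the endpoint bilinear restriction theorem for general phases. These results follow from an asymmetric inequality in which only one of the surfaces is curved.

## 1. Introduction

Let $S_1,\dots,S_k$ be compact pieces of smooth hypersurfaces in $\mathbb R^n$, with unit normals $N_j$, second fundamental forms $\mathrm{II}_j$, and extension operators $E_jf(x)=\int_{S_j}e^{ix\cdot\xi}f\,d\sigma$. Consider the following conditions, imposed at every $k$-tuple of points.

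- **(T)** The normals $N_1,\dots,N_k$ are linearly independent.
- **(C$_j$)** The form $\mathrm{II}_j$ is nondegenerate on $\{N_1,\dots,N_k\}^\perp$.

Condition (C$_j$) is automatic for the sphere and the paraboloid. The $k$-linear restriction conjecture (see [Be, G2], and [BC] for this general form) asserts that under these conditions $\prod_jE_j$ maps $L^2\times\dots\times L^2$ to $L^p$ for $p$ down to
$$p_{n,k}=\frac{2(n+k)}{k(n+k-2)}.$$
Standard examples show that no smaller exponent is possible [G2].

### Previous results

Up to the endpoint, the following cases were known.

- The case $k=2$ is due to Wolff [W] for the cone and Tao [T2] for the paraboloid. More general surfaces were treated by Vargas [V], S. Lee [L1] and Bejenaru [B1]. Candy [Ca] obtained mixed norms and the sharp dependence on the phases.
- The case $k=n$ is due to Bennett, Carbery and Tao [BCT].
- The case $k=n-1$ is due to Bejenaru [B4], who also treated general $k$ for a special class of surfaces with conical structure [B3].
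- The case $k=n-2$ was recently obtained by Temur [Te].

For $3\le k\le n-3$ the conjecture was open even for the paraboloid. Guth [G2] proved a weaker "$k$-broad" substitute.

The exact endpoint for $k=2$ was proved by Tao [T1] for the cone, and by J. Lee [JL] and Yang [Y1] for the paraboloid. See [Y1] for variants of the cone result and [Y2, §6] for the sphere. For general phases the endpoint was left open in [B1, Ca].

### New results

**Theorem 1.** *Let $2\le k\le n-1$, and assume (T) and (C$_1$),…,(C$_k$). Then for every $\varepsilon>0$ and every ball $B_R$ of radius $R\ge1$,*
$$\Big\|\prod_{j=1}^kE_jf_j\Big\|_{L^{p_{n,k}}(B_R)}\lesssim_\varepsilon R^\varepsilon\prod_{j=1}^k\|f_j\|_2 .$$
*For every $p>p_{n,k}$,*
$$\Big\|\prod_{j=1}^kE_jf_j\Big\|_{L^p(\mathbb R^n)}\lesssim_p\prod_{j=1}^k\|f_j\|_2 .$$

More generally, for $\lambda\ge1$ consider
$$T_jf(x)=\int_{\mathbb R^{n-1}}e^{i\lambda\phi_j(x/\lambda,\omega)}a_j(x/\lambda,\omega)f(\omega)\,d\omega .$$
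Here $a_j\in C_c^\infty(\mathbb R^n\times\mathbb R^{n-1})$, and $\phi_j$ is smooth and real with $\operatorname{rank}\partial_x\partial_\omega\phi_j=n-1$ near $\operatorname{supp}a_j$. For fixed $x$, the map $\omega\mapsto\partial_x\phi_j(x,\omega)$ parametrises a hypersurface. Conditions (T) and (C$_j$) now refer to these hypersurfaces, at all $(x,\omega_1,\dots,\omega_k)$ with $(x,\omega_i)\in\operatorname{supp}a_i$ for every $i$.

**Theorem 2.** *Let $2\le k\le n$, and assume (T) and (C$_1$). If $\|f_j\|_2=1$ for all $j$, then*
$$\int_{\mathbb R^n}\Big(|T_1f_1|^{n-k}\prod_{j=1}^k|T_jf_j|^2\Big)^{\frac2{n+k-2}}\,dx\lesssim_\varepsilon\lambda^\varepsilon. \tag{1.1}$$
*If all the conditions (C$_j$) hold, then $\|\prod_jT_jf_j\|_{L^p}\lesssim_\varepsilon\lambda^\varepsilon\prod_j\|f_j\|_2$ for all $p\ge p_{n,k}$.*

For positive definite phases, the last statement is the $k$-linear Hörmander conjecture of [GHI]. To my knowledge it was known only for $k=1$ (Stein), $k=2$ [L2] and $k=n$ [BCT].

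**Theorem 3.** *Let $k=2$ and $n\ge3$, and assume (T) and (C$_1$). Then, uniformly in $\lambda$,*
$$\int_{\mathbb R^n}|T_1f_1|^2|T_2f_2|^{4/n}\,dx\lesssim\|f_1\|_2^2\|f_2\|_2^{4/n}. \tag{1.2}$$
*If (C$_2$) also holds, then $\|T_1f_1\,T_2f_2\|_{L^{(n+2)/n}}\lesssim\|f_1\|_2\|f_2\|_2$. The same estimates hold for $E_1,E_2$.*

In the setting of [Ca], with $n-1$ space dimensions, this reaches the critical line excluded there. The curvature hypothesis below is the qualitative form of Candy's condition (A1′).

**Corollary 4.** *Let $n\ge3$ and $u_j=e^{it\Phi_j(-i\nabla)}g_j$, where $\widehat g_j$ is supported in a compact set $\Lambda_j\subset\mathbb R^{n-1}$ and $\Phi_j$ is smooth near $\Lambda_j$. Suppose that for all $\xi_j\in\Lambda_j$ the vector $\nabla\Phi_1(\xi_1)-\nabla\Phi_2(\xi_2)$ is nonzero, and each $\nabla^2\Phi_j(\xi_j)$ is nondegenerate on its orthogonal complement. Then*
$$\|u_1u_2\|_{L^q_tL^r_x}\lesssim\|g_1\|_2\|g_2\|_2\qquad\text{for}\quad\frac1q+\frac n{2r}=\frac n2,\quad q\ge\frac{n+2}n .$$
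*For $q\ge2$, no assumption on $\nabla^2\Phi_2$ is needed.*

We do not remove the $\varepsilon$ loss at $p=p_{n,k}$ when $k\ge3$. We also do not track how the constants depend on the phases.

### Method

Suppose $N_j\approx e_j$. We show that every finite set of lattice points has a large subset with a rough product structure. This subset has $c_1c_2\cdots c_k$ points. For each $j\ge2$ it lies on $c_j$ Lipschitz hypersurfaces transverse to $e_j$. It also lies on $c_1$ nearly flat Lipschitz graphs over $\operatorname{span}(e_2,\dots,e_k)$.

An energy estimate controls $T_jf_j$ on the hypersurfaces. The Stein–Tomas argument controls $T_1f_1$ on the graphs, once we have a dispersive estimate between two such graphs. We prove that estimate by a butterfly factorisation.

Several ingredients have precedents. Losing a constant at each scale in a large base is the device of [G1, B2]. Coverings by Lipschitz graphs appear in [ACP], and the pruning of trees is a standard pigeonholing argument. The butterfly factorisation comes from numerical analysis; see [CDY]. Section 7 adapts the orthogonality and Cauchy–Schwarz argument behind the wave tables of [T1] and [Ca, §9], and ends with a summation in the style of [KT]. The proofs use no previous restriction or Kakeya theorem.

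## 2. Preliminaries

### Localisation and notation

Fix $\varepsilon>0$ and a base point $(x^0,\omega_1^0,\dots,\omega_k^0)$ at which (T) and (C$_1$) hold. For (1.1) and (1.2), it suffices to find $\delta>0$ such that the estimate holds when each $a_j$ is supported in the $\delta$-ball about $(x^0,\omega_j^0)$. Indeed, split each $a_j$ by a sufficiently fine partition of unity. By compactness, every $k$-tuple of pieces either is of this form for some base point, or has $x$-supports with empty intersection.

The hypotheses are invariant under affine changes of $x$ and of each $\omega_j$. We may therefore take the base point to be $0$, with $N_j=e_j$ there. Thus the $(n-1)\times n$ matrix $\partial_x\partial_\omega\phi_j(0,0)$ has kernel $\mathbb Re_j$. Put
$$m=k-1,\qquad d=n-k,\qquad V=\operatorname{span}(e_2,\dots,e_k).$$
Write $x=(x_1,x')$ and $\omega=(\eta,\zeta)\in\mathbb R^m\times\mathbb R^d$. After a linear change of $\omega_1$,
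$$\partial_{x_1}\partial_\omega\phi_1(0,0)=0,\qquad\partial_{x'}\partial_\omega\phi_1(0,0)=I. \tag{2.1}$$
Let $B=\partial_{x_1}\partial_\omega^2\phi_1(0,0)$. Condition (C$_1$) says that the block $B_{\zeta\zeta}$ is invertible.

We take $\delta$ to be a small power of $2$. Constants written $C$ or $O(\cdot)$ depend only on $n$, the phases, the base point and orders of differentiation. **They do not depend on $\varepsilon$ or $\delta$.** Constants in $\lesssim$ may also depend on $\varepsilon$, $\delta$ and the amplitudes.

It suffices to prove our estimates with the integral replaced by a sum over a translate $\mathcal L$ of $\mathbb Z^n$, uniformly in the translate. Matrix norms are $\ell^2$ operator norms, and $\pi_U$ is the orthogonal projection onto a subspace $U$.

### Two standard tools

For a function $G$ on a product of two sets, let
$$\|G\|_\otimes=\inf\Big\{\sum_i\|g_i\|_\infty\|h_i\|_\infty:\ G(x,y)=\sum_ig_i(x)h_i(y)\Big\}.$$
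We use the following properties.

- Multiplying a matrix entrywise by $G$ increases its norm by a factor of at most $\|G\|_\otimes$.
- The norm is submultiplicative, so $\|e^{iG}\|_\otimes\le e^{\|G\|_\otimes}$.
- The norm does not increase when we substitute an arbitrary function of $x$ for $x$, and an arbitrary function of $y$ for $y$.
- If $Q,Q'$ are cubes of side $\rho$ and $|\partial^\alpha G|\le C_\alpha\rho^{-|\alpha|}$ on $2Q\times2Q'$, then $\|G\|_\otimes\le C$ on $Q\times Q'$.

The first three are immediate. For the last, cut off smoothly and expand in a Fourier series.

**Lemma 2.1 (large sieve).** *Let $q\subset\mathbb R^\ell$ be a cube of side $s\ge1$, and let $Y\subset q$ have $O(1)$ points in each unit ball. Let $\xi_i=O(1)$ be frequencies, with $O(1)$ of them in each ball of radius $1/s$. Suppose $|\partial^\alpha A_i|\le C_\alpha s^{-|\alpha|}$ on $2q$. Then the matrix $(A_i(x)e^{ix\cdot\xi_i})_{x\in Y,\,i}$ has norm $O(s^{\ell/2})$.*

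*Proof.* Multiply each $A_i$ by a bump function adapted to $2q$ and equal to $1$ on $q$. Integration by parts bounds the $L^2$ inner products of the functions $A_ie^{ix\cdot\xi_i}$ by $Cs^\ell(1+s|\xi_i-\xi_{i'}|)^{-\ell-1}$. By Schur's test, $F=\sum_ic_iA_ie^{ix\cdot\xi_i}$ satisfies $\|F\|_2^2\le Cs^\ell\sum|c_i|^2$. The same argument applies to the derivatives of $F$. Finally, $\sum_Y|F|^2\le C\|F\|_{H^\ell}^2$ by Sobolev embedding on unit balls. ∎

### Sheets, leaves and energy estimates

The kernel of $T_jT_j^*$ is
$$K_j(x,y)=\int e^{i(x-y)\cdot\Sigma_j(x/\lambda,\,y/\lambda,\,\omega)}a_j(x/\lambda,\omega)\overline{a_j(y/\lambda,\omega)}\,d\omega, \tag{2.2}$$
where $\Sigma_j(\bar x,\bar y,\omega)=\int_0^1\partial_x\phi_j(\bar y+\sigma(\bar x-\bar y),\omega)\,d\sigma$. On $\mathcal L\times\mathcal L$ it has finitely many nonzero entries. For $X\subset\mathcal L$ put
$$M_j(X)=\sup_{\|f\|_2=1}\sum_{x\in X}|T_jf(x)|^2=\|1_XK_j1_X\|.$$
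This quantity is subadditive in $X$, and
$$\|1_XK_j1_Y\|^2\le M_j(X)M_j(Y). \tag{2.3}$$

A set is a **$(j,\theta)$-sheet** if any two of its points satisfy
$$\operatorname{dist}(x-y,\mathbb Re_j)\ge\theta|x-y|.$$
It is a **$\nu$-leaf over a subspace $U$** if any two of its points satisfy
$$|\pi_{U^\perp}(x-y)|\le\nu|\pi_U(x-y)|.$$

**Lemma 2.2.** *If $X\subset\mathcal L$ is a $(j,\theta)$-sheet and $\theta\ge C\delta$ with $C$ large enough, then $M_j(X)\lesssim1$.*

*Proof.* The $\omega$-gradient of the phase in (2.2) is $\partial_x\partial_\omega\phi_j(0,0)(x-y)+O(\delta|x-y|)$. For $x,y\in X$ it has size $\gtrsim|x-y|$. Integration by parts gives $|K_j(x,y)|\lesssim(1+|x-y|)^{-n-1}$, and Schur's test finishes the proof. ∎

Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Let $\chi_1=\chi$, and let $\chi_R(t)=\chi(t/R)-\chi(2t/R)$ for $R=2,4,8,\dots$. Decompose
$$K_1=\sum_RK^R,\qquad K^R(x,y)=\chi_R(x_1-y_1)K_1(x,y).$$
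For $R\ge2$, the piece $K^R$ vanishes unless $R\le4\delta\lambda$. For every $X\subset\mathcal L$ we have
$$\|K^R\|\lesssim R,\qquad\|1_XK^R\|\lesssim\big(R\,M_1(X)\big)^{1/2}. \tag{2.4}$$
To see this, note that each hyperplane $x_1=\text{const}$ is a $(1,1)$-sheet. Hence a slab of width $R$ in the $x_1$ direction has $M_1\lesssim R$. Cut $\mathcal L$ into such slabs. The matrix $K^R$ couples each slab to $O(1)$ others, and $\|\chi_R(x_1-y_1)\|_\otimes\le C$ on each pair of slabs. Now apply (2.3).

## 3. Rough product structure of finite sets

**Lemma 3.1.** *Given $\nu,\varepsilon>0$, there are $\theta,c>0$ with the following property. Every nonempty $X\subset\mathcal L$ of diameter at most $D$, where $D\ge2$, has a subset $X'$ such that, for some positive integers $c_1,\dots,c_k$:*

1. *$|X'|=c_1c_2\cdots c_k\ge cD^{-\varepsilon}|X|$;*
2. *$X'$ is a disjoint union of $c_1$ sets that are $\nu$-leaves over $V$;*
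3. *for each $j=2,\dots,k$, the set $X'$ is a union of $c_j$ sets that are $(j,\theta)$-sheets.*

*Proof.* Choose an integer $L\ge2$ with $\sqrt n\le\nu(L-1)$. Then choose an integer $P\ge2$ so large that
$$Z:=2L^n(1+n\log_2P)$$
satisfies $Z^k\le P^\varepsilon$. After a translation, $X\subset\{0,\dots,P^S-1\}^n$ with $P^S\le PD$. Expand each point in base $P$:
$$x=\sum_{s=0}^{S-1}P^sx^{(s)},\qquad x^{(s)}\in\{0,\dots,P-1\}^n.$$

Split each digit $x^{(s)}$ into $k$ *letters*. The letter of type $1$ is the vector $\pi_{V^\perp}x^{(s)}$. For $2\le j\le k$, the letter of type $j$ is the coordinate $x_j^{(s)}$. List the letters from the most significant digit to the least, and within each digit in increasing order of type. The points of $X$ become words of length $kS$, whose prefixes form a tree.

We prune this tree one level at a time, starting from the bottom. At each level we do three things.

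- At each node, keep only the children whose letters lie in the most popular residue class modulo $L$, taken coordinatewise.
- Discard at most half of these children, so that their number is a power of $2$.
- Among the at most $1+n\log_2P$ possible values of this number, select the one accounting for the most words. Keep only the nodes with that value.

When a level is treated, all children of its nodes have equally many surviving words below them. So each level retains at least a fraction $1/Z$ of the words. The final set $X'$ satisfies
$$|X'|\ge Z^{-kS}|X|\ge(PD)^{-\varepsilon}|X|.$$
In its tree, the number of children of a node depends only on the level, and sibling letters are congruent modulo $L$.

Label the children of each node $1,2,3,\dots$. Each point of $X'$ then corresponds to a sequence of labels. Let $c_j$ be the product of the branching numbers at the levels of type $j$. Then $|X'|=c_1\cdots c_k$, and fixing all the labels of type $j$ partitions $X'$ into $c_j$ classes.

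Let $x\ne y$ be points of $X'$. Suppose their first differing letter lies in digit $s$ and has type $i$. The two letters are siblings, so they have different labels and are congruent modulo $L$. Consequently $|x-y|\le\sqrt nP^{s+1}$, and one of the coordinates of $x-y$ belonging to type $i$ has size at least $(L-1)P^s$.

If $x,y$ have the same labels of type $1$, then $i\ne1$. Their type $1$ letters therefore agree down to and including digit $s$. Hence
$$|\pi_{V^\perp}(x-y)|\le\sqrt nP^s\le\nu(L-1)P^s\le\nu|\pi_V(x-y)|.$$
This proves (2).

If $x,y$ have the same labels of type $j\ge2$, then $i\ne j$, so $\operatorname{dist}(x-y,\mathbb Re_j)\ge P^s$. This proves (3) with $\theta=1/(\sqrt nP)$. ∎

## 4. Reduction to a model phase

The full matrix $B$ may be singular, as it is for the cone. We remove this degeneracy by adding $m$ variables. Put
$$\mathbf L=\mathcal L\times\mathbb Z^m,\qquad\mathbf V=V\times\mathbb R^m\subset\mathbb R^{n+m},$$
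so that $\dim\mathbf V=2m$. We regard functions on $\mathbb R^n$ as functions on $\mathbb R^{n+m}$ that are independent of the new variables.

A **model phase at scale $R$** consists of two dyadic cubes $Q,Q'\subset\mathbb R^{n+m}$ of side $\delta R$ and a real function $\Psi$ on $2Q\times2Q'$ such that
$$|\partial^\alpha\Psi|\le C_\alpha R^{1-|\alpha|},\qquad(R\,\partial_x\partial_y\Psi)\big|_{\mathbf V\times\mathbf V}=A+O(\delta). \tag{4.1}$$
Here $A$ is a constant $2m\times2m$ matrix with $\|A\|,\|A^{-1}\|\le C$. In particular,
$$\text{every entry of }R\nabla^2\Psi\text{ satisfies }\|\cdot\|_\otimes\le C\text{ on }Q\times Q'. \tag{4.2}$$

**Lemma 4.1.** *Let $\delta$ be small and $R\ge\delta^{-4}$. Let $w,w'$ be functions on $\mathcal L$ with $|w|,|w'|\lesssim1$. Then*
$$\|wK^Rw'\|\lesssim R^{-n}+R^{-m-d/2}\sup\Big\|\big(w(x)e^{i\Psi(x,y)}w'(y)\big)_{x\in Q\cap\mathbf L,\ y\in Q'\cap\mathbf L}\Big\|,$$
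*where the supremum is over model phases at scale $R$.*

*Proof.* We may assume $R\le4\delta\lambda$.

*Lifting.* For $\mathbf z=(z,b)\in\mathbb R^n\times\mathbb R^m$ and $\beta\in\mathbb R^m$, define
$$\Theta(\mathbf z,\bar x,\bar y;\omega,\beta)=z\cdot\Sigma_1(\bar x,\bar y,\omega)+b\cdot\beta+z_1\,\eta\cdot\beta .$$
Let $\chi_0$ be smooth and supported in $|\beta|\le\delta$, with $\chi_0(0)=1$. For $\mathbf x,\mathbf y\in\mathbb R^{n+m}$ lying above $x,y\in\mathbb R^n$, put
$$\mathbf K^R(\mathbf x,\mathbf y)=\chi_R(x_1-y_1)\iint e^{i\Theta(\mathbf x-\mathbf y,\,x/\lambda,\,y/\lambda;\,\omega,\beta)}a_1(x/\lambda,\omega)\overline{a_1(y/\lambda,\omega)}\chi_0(\beta)\,d\omega\,d\beta .$$
On $\ell^2(\mathbf L)$, the operator $w\mathbf K^Rw'$ is a convolution in the $\mathbb Z^m$ variable. Its matrix-valued multiplier is continuous in $\beta$ and equals $(2\pi)^mwK^Rw'$ at $\beta=0$. Hence $\|wK^Rw'\|\le\|w\mathbf K^Rw'\|$.

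*The nonstationary part.* By (2.1), $\nabla_{\omega,\beta}\Theta=(z',b)+O(\delta|z|)$ on the support of the amplitude. Thus $\mathbf K^R$ decays faster than any power of $R+|\mathbf x-\mathbf y|$, unless $\mathbf z=\mathbf x-\mathbf y$ satisfies
$$R/2\le|z_1|\le2R,\qquad|(z',b)|\le C\delta R,\qquad|x|,|y|\le\delta\lambda. \tag{4.3}$$
Tile $\mathbb R^{n+m}$ by dyadic cubes of side $\delta R$. Call a pair $(Q,Q')$ *active* if $Q\times Q'$ contains a point satisfying (4.3). The inactive pairs contribute $\lesssim R^{-n}$ by Schur's test. Each cube belongs to $\lesssim1$ active pairs, so it suffices to treat one active pair. On $2Q\times2Q'$ we then have, for some $t$ with $1/2\le|t|\le2$,
$$p:=\big((\mathbf x-\mathbf y)/R,\ x/\lambda,\ y/\lambda\big)=(te_1,0,0)+O(\delta).$$

*Stationary phase.* At $p=(te_1,0,0)$, the function $\Theta(p;\cdot)$ has a critical point at the origin. Its Hessian in the variables $(\eta,\zeta,\beta)$ is $t\mathbf B$, where
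$$\mathbf B=\begin{pmatrix}B_{\eta\eta}&B_{\eta\zeta}&I\\B_{\zeta\eta}&B_{\zeta\zeta}&0\\I&0&0\end{pmatrix},\qquad\det\mathbf B=\pm\det B_{\zeta\zeta}\ne0.$$
By the implicit function theorem, for nearby $p$ there is exactly one critical point in a fixed ball about the origin, and it is nondegenerate. Let $\psi(p)$ be the critical value. The smooth function $\psi$ and its domain do not depend on $\delta$.

Since $\Theta$ is linear in $\mathbf z$, the phase in $\mathbf K^R$ is $R\,\Theta(p;\omega,\beta)$. There are $2m+d$ variables of integration. Stationary phase with parameters [H, §7.7] shows that the integral equals $R^{-m-d/2}e^{iR\psi(p)}$ times a function whose $p$-derivatives of each order are $\lesssim1$. Since $R\le\lambda$, we obtain on $Q\times Q'$
$$\mathbf K^R=R^{-m-d/2}e^{i\Psi}\mathcal A,\qquad\Psi=R\psi(p),\qquad\|\mathcal A\|_\otimes\lesssim1.$$

It remains to verify (4.1). The derivative bounds are clear. By (2.1), the mixed derivative of $\Theta$ in $(z',b)$ and $(\omega,\beta)$ is the identity at the base point. Differentiating the critical point equation gives
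$$\partial^2_{(z',b)}\psi(te_1,0,0)=-t^{-1}\mathbf B^{-1}.$$
Since $R/\lambda=O(\delta)$, the second part of (4.1) follows, with $A$ equal to the $(\eta,\beta)$ block of $t^{-1}\mathbf B^{-1}$. By Jacobi's identity for complementary minors, this block of $\mathbf B^{-1}$ has determinant $\det B_{\zeta\zeta}/\det\mathbf B=\pm1$. Hence $\|A^{-1}\|\le C$. ∎

## 5. A Stein–Tomas theorem for leaves

The next lemma is Hörmander's $L^2$ estimate for a phase restricted to two Lipschitz graphs. The restricted phase is too rough for repeated integration by parts, so we factor the matrix instead.

**Lemma 5.1.** *For every $\varepsilon>0$ there is $\nu>0$ such that the following holds when $\delta\le\nu$. Let $\Psi$ be a model phase at scale $R$, and let $\Gamma\subset Q\cap\mathbf L$ and $\Gamma'\subset Q'\cap\mathbf L$ be $\nu$-leaves over $\mathbf V$. Then*
$$\big\|(e^{i\Psi(x,y)})_{x\in\Gamma,\,y\in\Gamma'}\big\|\lesssim R^{m+\varepsilon}.$$

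*Proof.* Let $P$ be a large power of $2$, to be chosen, and put $\nu=P^{-2m-1}$. Write $\pi=\pi_{\mathbf V}$ and $H=R\,\partial_x\partial_y\Psi$. A leaf lying over a cube of side $\rho$ in $\mathbf V$ has diameter $O(\rho)$. We will use the identity
$$\begin{aligned}\Delta(x,\tilde x;y,\tilde y)&:=\Psi(x,y)-\Psi(x,\tilde y)-\Psi(\tilde x,y)+\Psi(\tilde x,\tilde y)\\&=\frac1R\int_0^1\!\!\int_0^1(x-\tilde x)\cdot H\big(\tilde x+\sigma(x-\tilde x),\,\tilde y+\sigma'(y-\tilde y)\big)(y-\tilde y)\,d\sigma\,d\sigma'.\end{aligned} \tag{5.1}$$

For dyadic $r$ with $1\le r\le R$, let $\mathcal N(r)$ be the largest norm of $(e^{i\Psi(x,y)})_{\Gamma\times\Gamma'}$ among $\nu$-leaves $\Gamma\subset Q\cap\mathbf L$ and $\Gamma'\subset Q'\cap\mathbf L$ such that

- $\Gamma$ lies over a single dyadic cube of side $r$;
- $\Gamma'$ has at most one point over each dyadic cube of side $R/r$.

Since $\pi$ is injective on a leaf, the norm we want is at most $\mathcal N(R)$. Both sets in the definition have at most $r^{2m}$ points, so $\mathcal N(r)\le r^{2m}$. We claim that
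$$\mathcal N(r)\le CP^m\,\mathcal N(r/P)\qquad(P\le r\le R), \tag{5.2}$$
with $C$ independent of $P$. Iterating gives $\mathcal N(R)\le P^{2m}R^{m+\log_PC}$, which proves the lemma when $P$ is large.

To prove (5.2), partition $\Gamma$ into groups $I$ lying over dyadic cubes of side $r/P$. Partition $\Gamma'$ into groups $J$ lying over dyadic cubes of side $PR/r$. Choose representatives $x_I\in I$ and $y_J\in J$. For $x\in I$ and $y\in J$,
$$\Psi(x,y)=\Psi(x,y_J)+\big[\Psi(x_I,y)-\Psi(x_I,y_J)\big]+\Delta(x,x_I;y,y_J).$$

Here $x_I$ is a function of $x$ alone, and $y_J$ is a function of $y$ alone. Moreover $|x-x_I|\le Cr/P$ and $|y-y_J|\le CPR/r$. By (4.2) and (5.1), the last term therefore satisfies $\|\cdot\|_\otimes\le C$ on the whole of $\Gamma\times\Gamma'$. We may delete it at the cost of a factor $e^C$.

The remaining matrix is the product $UW$, where
$$(Wg)(I,J)=\sum_{y\in J}e^{i[\Psi(x_I,y)-\Psi(x_I,y_J)]}g(y),$$
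$$(Uh)(x)=\sum_Je^{i\Psi(x,y_J)}h(I,J)\qquad(x\in I).$$
The operator $U$ is block diagonal in $I$, and each block is admissible in the definition of $\mathcal N(r/P)$. Thus $\|U\|\le\mathcal N(r/P)$.

The operator $W$ is block diagonal in $J$, and each block has at most $P^{2m}$ rows and $P^{2m}$ columns. Fix $J$ and a point $x_0\in\Gamma$. Up to unimodular factors depending only on $y$, the entries of the block are $e^{i\Delta(x_I,x_0;y,y_J)}$. We have $|x_I-x_0|\,|y-y_J|\le CPR$. Hence (4.1), (5.1) and the leaf property give
$$\Delta(x_I,x_0;y,y_J)=z_I\cdot\xi_y+O(\nu P),$$
where
$$z_I=\frac Pr\,\pi(x_I-x_0),\qquad\xi_y=\frac r{PR}\,A\pi(y-y_J).$$

The points $z_I$ lie in a cube of side $2P$ in $\mathbf V$, with $O(1)$ in each unit ball. The frequencies $\xi_y$ are $O(1)$, with $O(1)$ in each ball of radius $1/P$. By Lemma 2.1, the matrix $(e^{iz_I\cdot\xi_y})$ has norm $O(P^m)$. The error matrix has norm $O(P^{2m}\cdot\nu P)=O(1)$. Therefore $\|W\|\le CP^m$, and (5.2) follows. ∎

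**Proposition 5.2.** *Let $\nu$ be as in Lemma 5.1, and let $\delta\le\nu$ be small. Suppose $X\subset\mathcal L$ has diameter at most $D$, where $D\ge2$, and is a disjoint union of $c_1$ sets that are $\nu$-leaves over $V$. Then*
$$M_1(X)\lesssim D^{2\varepsilon}c_1^{2/(d+2)}.$$

*Proof.* If $\Gamma$ is a $\nu$-leaf over $V$, then $\Gamma\times\mathbb Z^m$ is a $\nu$-leaf over $\mathbf V$. For any two of the leaves, Lemmas 4.1 and 5.1 therefore give
$$\|1_\Gamma K^R1_{\Gamma'}\|\lesssim R^{-d/2+\varepsilon}.$$
For $R<\delta^{-4}$ this bound follows from (2.4).

The matrix $1_XK^R1_X$ is a $c_1\times c_1$ array of such blocks. Combining this with (2.4),
$$\|1_XK^R1_X\|\lesssim\min\big(R,\ c_1R^{-d/2+\varepsilon}\big)\le R^\varepsilon c_1^{2/(d+2)}.$$
Now sum over dyadic $R\le2D$. ∎

## 6. Proofs of Theorems 1 and 2

Given $\varepsilon$, choose $\nu$ by Lemma 5.1, then $\theta$ by Lemma 3.1, and finally $\delta$ small enough for Lemma 2.2 and Proposition 5.2. Let $\|f_j\|_2=1$, and write
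$$u_j=T_jf_j,\qquad G=|u_1|^d\prod_{j=1}^k|u_j|^2,\qquad\kappa=\frac2{n+k-2}.$$

Let $X\subset\mathcal L$ be nonempty with diameter at most $D$, and take $X'$ from Lemma 3.1. Lemma 2.2 gives $M_j(X')\lesssim c_j$ for $j\ge2$, and Proposition 5.2 bounds $M_1(X')$. Since $c_1\cdots c_k=|X'|$, we obtain
$$\big(1+M_1(X')\big)^{\frac{d+2}2}\prod_{j=2}^k\big(1+M_j(X')\big)\lesssim D^{C\varepsilon}|X'|,\qquad|X'|\gtrsim D^{-\varepsilon}|X|. \tag{6.1}$$

Suppose that $|u_j|\ge\alpha_j$ on $X$ for every $j$. Then $M_j(X')\ge\alpha_j^2|X'|$. Since $\frac{d+2}2+(k-1)-1=1/\kappa$, inequality (6.1) gives
$$|X|\lesssim D^{C\varepsilon}\Big(\alpha_1^d\prod_{j=1}^k\alpha_j^2\Big)^{-\kappa}. \tag{6.2}$$

**Proof of Theorem 2.** The functions $u_j$ are bounded and supported in $|x|\le\lambda$. For large $C$, the points at which some $|u_j|\le\lambda^{-C}$ contribute $\lesssim1$ to $\sum_{\mathcal L}G^\kappa$. The other points split into $\lesssim(\log2\lambda)^k$ sets, on each of which every $|u_j|$ is constant up to a factor of $2$. By (6.2), each set contributes $\lesssim\lambda^{C\varepsilon}$. As $\varepsilon$ is arbitrary, this proves (1.1).

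If all the conditions (C$_j$) hold, we may apply (1.1) with each index in the role of $1$. The geometric mean of the $k$ integrands is
$$\prod_j|u_j|^{\kappa(2+d/k)}=\prod_j|u_j|^{p_{n,k}}.$$
Hölder's inequality gives the estimate for $p=p_{n,k}$. Larger $p$ follow because the $u_j$ are bounded. ∎

**Proof of Theorem 1.** The hypotheses persist on slightly larger patches, so we may insert smooth cutoffs. In local coordinates, $E_j$ then agrees on a ball of radius comparable to $\lambda$ with an operator $T_j$ whose phase is linear in $x$. The local estimate thus follows from Theorem 2 and translation invariance.

For the global estimate, fix $\kappa'>\kappa$, take $\varepsilon$ small, and localise as above. Letting $\lambda\to\infty$ shows that (6.1) holds for the localised extension operators. Their kernels depend only on $x-y$. Since $d\ge1$, each patch has a nonvanishing principal curvature, and van der Corput's lemma gives $|K_j(x,y)|\lesssim|x-y|^{-1/2}$.

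We claim that $D$ in (6.1) can be replaced by $C|X|^4$. Join two points of the finite set $X$ if their distance is at most $|X|^2$. Each connected component has diameter at most $|X|^3$. Translate the components by integer vectors so that they remain $|X|^2$ apart and their union $\tilde X$ has diameter $O(|X|^4)$.

The entries of $K_j$ within a component are unchanged. Entries between different components are $\lesssim1/|X|$ both before and after the translation. Hence $1+M_j$ takes comparable values on corresponding subsets of $X$ and $\tilde X$. Applying (6.1) to $\tilde X$ proves the claim.

Now let $u_j=E_jf_j$. In place of (6.2), we obtain
$$\#\{x\in\mathcal L:|u_j(x)|\ge\alpha_j\text{ for all }j\}\lesssim\Big(\alpha_1^d\prod_j\alpha_j^2\Big)^{-\kappa/(1-C\varepsilon)}.$$
For small $\varepsilon$ we have $\kappa/(1-C\varepsilon)<\kappa'$. Summing over dyadic $\alpha_j\lesssim1$ gives $\sum_{\mathcal L}G^{\kappa'}\lesssim1$. Taking geometric means as before yields the global estimate with $p=p_{n,k}\kappa'/\kappa$. ∎

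## 7. The bilinear endpoint

Now let $k=2$, so that $m=1$ and $d=n-2\ge1$. Fix a sufficiently small $\delta$. Let $u=T_2f_2$, where $\|f_2\|_2=1$ and $f_2$ is supported in $|\omega|\le\delta$. In place of Lemma 5.1 we use a dispersive estimate with no loss.

**Proposition 7.1.** *On $\ell^2(\mathcal L)$ we have $\|uK^Ru\|\lesssim R^{-d/2}$.*

*Proof.* Since $|u|\lesssim1$, by (2.4) we may assume $\delta^{-4}\le R\le4\delta\lambda$. By Lemma 4.1, it suffices to show that for each model phase
$$\Big|\sum_{x\in Q\cap\mathbf L}\ \sum_{y\in Q'\cap\mathbf L}g(x)u(x)e^{i\Psi(x,y)}u(y)g'(y)\Big|\lesssim R\,\|g\|_2\|g'\|_2. \tag{7.1}$$
Here $x,y\in\mathbb R^{n+1}$, and $u$ and $\phi_2$ do not depend on the last coordinate. We may assume that $u$ does not vanish identically on either cube. The first $n$ coordinates are then $O(\delta\lambda)$ on $2Q$ and $2Q'$.

Let $s$ be the power of $2$ with $\sqrt R\le s<2\sqrt R$. Divide $Q$ and $Q'$ into cubes $q$ and $q'$ of side $s$, with centres $x_q$ and $y_{q'}$.

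*Step 1: linearising the phase.* On each $q\times q'$, replace $\Psi$ by its first-order Taylor polynomial at $(x_q,y_{q'})$. By (4.2) and the integral form of the remainder, the difference satisfies $\|\cdot\|_\otimes\le Cs^2/R\le C$ on the whole of $(Q\cap\mathbf L)\times(Q'\cap\mathbf L)$. It therefore suffices to prove
$$\sum_{q,q'}|F(q,q')|\,|F'(q,q')|\lesssim s^2\|g\|_2\|g'\|_2, \tag{7.2}$$
where
$$F(q,q')=\sum_{x\in q\cap\mathbf L}g(x)u(x)e^{ix\cdot\partial_x\Psi(x_q,y_{q'})},$$
$$F'(q,q')=\sum_{y\in q'\cap\mathbf L}g'(y)u(y)e^{iy\cdot\partial_y\Psi(x_q,y_{q'})}.$$

*Step 2: wave packets.* Let $x_Q$ be the centre of $Q$, and put
$$\Phi(x,\omega)=\lambda\phi_2(x/\lambda,\omega)-\lambda\phi_2(x_Q/\lambda,\omega).$$
All $\omega$-derivatives of $\Phi$ are $O(s^2)$ on $2Q$.

Cut the function $h=f_2e^{i\lambda\phi_2(x_Q/\lambda,\cdot)}$ into pieces supported on cubes of side $1/s$ with centres $\tau\in s^{-1}\mathbb Z^{n-1}$. Only $\tau=O(\delta)$ occur. Expand each piece in a Fourier series on the concentric cube of side $2\pi/s$. With a fixed bump function $\varphi$ supported in $(-\pi,\pi)^{n-1}$ and equal to $1$ on $[-\frac12,\frac12]^{n-1}$, this gives
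$$h(\omega)=\sum_\tau\sum_{v\in s\mathbb Z^{n-1}}h_{\tau,v}\,s^{\frac{n-1}2}\varphi(s(\omega-\tau))e^{-iv\cdot(\omega-\tau)},\qquad\sum_{\tau,v}|h_{\tau,v}|^2\le C.$$

Fix $q\subset Q$ and put $\xi_\tau=\partial_x\Phi(x_q,\tau)$. For $x\in2q$ and $\omega=\tau+\sigma/s$ with $\sigma\in\operatorname{supp}\varphi$, Taylor's formula gives
$$\Phi(x,\omega)=\Phi(x_q,\tau)+(x-x_q)\cdot\xi_\tau+\frac\sigma s\cdot\partial_\omega\Phi(x_q,\tau)+e(x,\sigma).$$
All derivatives of $e$ in the variables $(x/s,\sigma)$ are bounded, because $s^2\le C\lambda$. Integrating by parts in $\sigma$ and applying Cauchy–Schwarz in $v$, we find that on $2q$
$$u(x)=\sum_\tau\mu_\tau(q)A_{\tau,q}(x)e^{ix\cdot\xi_\tau},\qquad|\partial^\alpha A_{\tau,q}|\lesssim s^{-|\alpha|}, \tag{7.3}$$
where
$$\mu_\tau(q)^2=s^{1-n}\sum_v|h_{\tau,v}|^2\Big(1+\frac{|\partial_\omega\Phi(x_q,\tau)-v|}s\Big)^{-n}.$$

Put $\varrho(q)=\sum_\tau\mu_\tau(q)^2$, which is positive. Define the *tubes*
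$$\mathcal T_{\tau,v}=\{q\subset Q:\ \partial_\omega\Phi(x_q,\tau)\in v+[0,s)^{n-1}\}.$$
Give $\mathcal T_{\tau,v}$ the weight $\gamma_{\mathcal T}=\sum_{v'}|h_{\tau,v'}|^2(1+|v-v'|/s)^{-n}$. Then
$$\varrho\lesssim s^{1-n}\sum_{\mathcal T}\gamma_{\mathcal T}1_{\mathcal T},\qquad\sum_{\mathcal T}\gamma_{\mathcal T}\lesssim1. \tag{7.4}$$
Recall that $\partial_x\partial_\omega\phi_2(0,0)$ has kernel $\mathbb Re_2$. Hence the difference $z$ of the centres of two cubes in the same tube satisfies
$$|\pi_{\mathbf V^\perp}z|\le C(\delta|z|+s). \tag{7.5}$$
The same construction on $Q'$ gives a function $\varrho'$ and tubes in $Q'$ with the same properties.

*Step 3: orthogonality.* Fix $q\subset Q$ and a tube $\mathcal T'$ in $Q'$. We claim that the frequencies
$$\xi_\tau+\partial_x\Psi(x_q,y_{q'}),$$
indexed by all pairs $(\tau,q')$ with $q'\in\mathcal T'$, number $O(1)$ in each ball of radius $1/s$.

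Suppose $(\tau,q')$ and $(\tilde\tau,\tilde q')$ give frequencies in the same ball, and let $z=y_{q'}-y_{\tilde q'}$. The bounds in (4.1) first give
$$|\xi_\tau-\xi_{\tilde\tau}|\le C(|z|/R+1/s).$$
Because $N_2=e_2$ at the base point, we also have
$$|\pi_{\mathbf V}(\xi_\tau-\xi_{\tilde\tau})|\le C\delta|\xi_\tau-\xi_{\tilde\tau}|,\qquad|\tau-\tilde\tau|\le C|\xi_\tau-\xi_{\tilde\tau}|.$$
Now take the $\mathbf V$-component of the difference of the two frequencies. Using (4.1) and (7.5), we get
$$|A\pi_{\mathbf V}z|\le C(\delta|z|+s).$$
Together with (7.5) and $\|A^{-1}\|\le C$, this gives $|z|\le Cs$ when $\delta$ is small. It follows that $|\tau-\tilde\tau|\le C/s$, which proves the claim.

Insert (7.3) into $F$ and apply Cauchy–Schwarz in $\tau$. The dual form of Lemma 2.1, in dimension $n+1$, then gives
$$\sum_{q'\in\mathcal T'}|F(q,q')|^2\lesssim s^{n+1}\varrho(q)\|g\|_{\ell^2(q)}^2 .$$

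*Step 4: conclusion.* Sum the last bound over the tubes in $Q'$, using (7.4) for $\varrho'$, and then sum over $q$. This gives
$$\sum_{q,q'}\frac{\varrho'(q')}{\varrho(q)}|F(q,q')|^2\lesssim s^2\|g\|_2^2 .$$
By symmetry,
$$\sum_{q,q'}\frac{\varrho(q)}{\varrho'(q')}|F'(q,q')|^2\lesssim s^2\|g'\|_2^2 .$$
The Cauchy–Schwarz inequality now yields (7.2). ∎

**Proof of Theorem 3.** By the $TT^*$ identity, (1.2) follows if the matrix $|u|^{2/n}K_1|u|^{2/n}$ has norm $\lesssim1$ on $\ell^2(\mathcal L)$. Let
$$X_l=\{x\in\mathcal L:\ 2^{-l-1}<|u(x)|^{4/n}\le2^{-l}\}.$$
For $l\le l'$ put $\rho=2^{(l+l')/2}$. Proposition 7.1 gives
$$\|1_{X_l}K^R1_{X_{l'}}\|\lesssim R^{-d/2}\rho^{n/2}=\rho\,(R/\rho)^{-d/2}. \tag{7.6}$$

First take $l=l'$. By (7.6) and the first bound in (2.4),
$$M_1(X_l)\lesssim\sum_R\min\big(R,\ 2^l(R/2^l)^{-d/2}\big)\lesssim2^l.$$
For general $l\le l'$, the second bound in (2.4) now gives
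$$\|1_{X_l}K^R1_{X_{l'}}\|\lesssim(2^lR)^{1/2}=\rho\,2^{-(l'-l)/4}(R/\rho)^{1/2}. \tag{7.7}$$
Summing the smaller of (7.6) and (7.7) over dyadic $R$, we obtain
$$\|1_{X_l}K_11_{X_{l'}}\|\lesssim2^{(l+l')/2}\,2^{-c|l-l'|},\qquad c=\frac d{4(d+1)}>0.$$
Since $K_1$ is self-adjoint, this also holds for $l>l'$.

Thus the $(l,l')$ block of $|u|^{2/n}K_1|u|^{2/n}$ has norm $\lesssim2^{-c|l-l'|}$. Schur's test proves (1.2).

If (C$_2$) also holds, apply (1.2) in both orders. The endpoint estimate then follows from Cauchy–Schwarz and the identity
$$|u_1u_2|^{\frac{n+2}n}=\big(|u_1|^2|u_2|^{4/n}\big)^{1/2}\big(|u_2|^2|u_1|^{4/n}\big)^{1/2}.$$
The estimates for $E_1,E_2$ follow by letting $\lambda\to\infty$. ∎

**Proof of Corollary 4.** For the graphs of $\Phi_1$ and $\Phi_2$, the hypotheses are exactly (T), (C$_1$) and (C$_2$). Theorem 3 gives the case $q=r=\frac{n+2}n$, and conservation of the $L^2$ norm gives $(q,r)=(\infty,1)$. Hölder's inequality gives the exponents between them.

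Without (C$_2$), use
$$\|u_1(t)u_2(t)\|_{L_x^{n/(n-1)}}^2\le\|g_2\|_2^{2-4/n}\int|u_1(t)|^2|u_2(t)|^{4/n}\,dx .$$
By (1.2), this gives the case $q=2$, and hence all $q\ge2$. ∎
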